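# Pebbling is hard to approximate within any constant, and black-white pebbling is PSPACE-complete at indegree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $K$, it is NP-hard to distinguish DAGs of indegree two that can be pebbled reversibly with $s$ pebbles from DAGs that need more than $Ks$ pebbles even in the black-white game. Hence the standard, reversible and black-white pebbling prices have no constant-factor approximation unless P = NP. The proof uses the recent Unique Games Theorem; hardness for some factor above 1 needs only the PCP theorem. We also prove that black-white pebbling is PSPACE-complete for indegree two. These results answer two open problems of Chan, Lauria, Nordström and Vinyals.

## 1. Introduction

Let $G$ be a DAG with a single sink. The *black-white pebble game* [CS76] has four moves:

- place a black pebble on an empty vertex whose predecessors all carry pebbles;
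- remove a black pebble;
- place a white pebble on an empty vertex;
- remove a white pebble from a vertex whose predecessors all carry pebbles.

A pebbling starts with no pebbles and ends with a black pebble on the sink and nothing else. Its *space* is the largest number of pebbles present at once, and $\mathrm{BW}(G)$ is the least possible space.

Forbidding white pebbles gives the standard game [PH70], with price $\mathrm{Peb}(G)$. If, in addition, a pebble may be removed only when all predecessors carry pebbles, we get the reversible game [Ben89], with price $\mathrm{Rev}(G)$. Thus
$$\mathrm{BW}(G)\le \mathrm{Peb}(G)\le \mathrm{Rev}(G).$$
The Dymond–Tompa and Raz–McKenzie prices both equal $\mathrm{Rev}(G)$ [Cha13].

### Previous results

Gilbert, Lengauer and Tarjan [GLT80] proved that computing $\mathrm{Peb}$ is PSPACE-complete. Chan, Lauria, Nordström and Vinyals [CLNV] proved the same for $\mathrm{Rev}$, and showed that both prices are PSPACE-hard to approximate within any additive constant. Demaine and Liu [DL17] raised the additive gap for $\mathrm{Peb}$ to $n^{1/3-\varepsilon}$.

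To our knowledge, no multiplicative hardness factor above 1 was known for any of the three prices. Such hardness was known for other measures:

- one-shot pebbling, under the Small Set Expansion hypothesis [WAPL14];
- cumulative pebbling cost, from Unique Games [BLZ20];
- treewidth and related parameters [Bon26].

Hertel and Pitassi [HP10] proved that computing $\mathrm{BW}$ is PSPACE-complete, but their proof needs unbounded indegree.

Multiplicative hardness and the complexity of $\mathrm{BW}$ at bounded indegree are the first two open problems in the conclusion of [CLNV]. Demaine and Liu call the second "a key open question in the field".

### New results

**Theorem 1.** Given a single-sink DAG $G$ of indegree at most two and an integer $s$, consider the problem of distinguishing
$$\mathrm{Rev}(G)\le s\qquad\text{from}\qquad \mathrm{BW}(G)>Ks .$$

(a) This problem is NP-hard for every constant $K$.

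(b) For some constant $K>1$, its NP-hardness follows without the Unique Games Theorem.

So, unless P = NP, no price lying between $\mathrm{BW}$ and $\mathrm{Rev}$ has a polynomial-time constant-factor approximation.

**Theorem 2.** From a single-sink DAG $G_0$ with $n$ vertices and arbitrary indegree, one can construct in polynomial time a single-sink DAG $G$ of indegree two with
$$\mathrm{BW}(G)=\mathrm{BW}(G_0)+n+2 .$$
Consequently, deciding whether $\mathrm{BW}(G)\le s$ is PSPACE-complete for indegree two.

### Results used

We use the following three hardness results.

**Unique Games Theorem** ([OAI26a], conjectured in [Kho02]). A unique game is a list of constraints $(u,v,\pi)$, where $\pi$ is a permutation of $[R]$. A labeling $\lambda$ satisfies the constraint if $\lambda(v)=\pi(\lambda(u))$. For every $\eta\in(0,1/2)$ there is an $R$ such that it is NP-hard to distinguish games in which some labeling satisfies at least a $1-\eta$ fraction of the constraints from games in which none satisfies more than an $\eta$ fraction.

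This is a 2026 preprint, released with a Lean formalization. Only Theorem 1(a) depends on it.

**Vertex cover** (the PCP theorem [ALMSS98] with [AK00]). For some $\delta>0$, it is NP-hard to distinguish graphs of maximum degree 3 with a vertex cover of size at most $b$ from those with none of size at most $(1+\delta)b$.

**Black-white pebbling** [HP10]. Deciding whether $\mathrm{BW}(G_0)\le s$ is PSPACE-complete when the indegree is unrestricted.

### The idea

Earlier reductions use a budget so tight that certain vertices cannot be recomputed. A player with $K$ times the budget escapes such arguments, so we instead make recomputation costly.

Our graph has a long main line, each step of which ties up one pebble. Many copies of a cut problem are attached to it. If the player does not keep a cut in some copy, recomputation forces him to repeat part of the main line while his earlier pebbles stay in place. The lengths are chosen so that the repetition costs at least as much as the cuts he avoided.

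## 2. Two tools

Fix a black-white pebbling of space at most $s$, and put $M=2s+1$. Append a move removing the final pebble, so that the pebbling starts and ends empty.

A *time* is the index of a configuration, and an *interval* is a nonempty set of consecutive times. An interval *covers* a set of vertices if each of them carries a pebble at some time in the interval. Intervals are *successive* if each ends no later than the next begins.

A *block* is a vertex set $Q$ with a *root* that is reachable from every vertex of $Q$ by a path inside $Q$. Its *inputs* are the predecessors of its vertices that lie outside $Q$. A vertex set is *occupied* when it contains a pebble. An interval $I$ *visits* $Q$ if $I$ covers the root and $Q$ is unoccupied at both ends of $I$.

**Lemma 3.**

(a) If $I$ visits $Q$, then $I$ has a subinterval $J$ throughout which $Q$ is occupied, and in which every vertex of $Q$ is at some time pebbled together with all its predecessors. In particular, $J$ covers the inputs of $Q$.

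(b) If $I$ covers the roots of $M$ disjoint blocks, it visits one of them.

(c) If $I$ covers the roots of $rM$ disjoint blocks, it contains $r$ successive intervals, each visiting one of the blocks.

*Proof.* (a) Take a time in $I$ when the root is pebbled. Let $J$ be the maximal interval around it in which $Q$ is occupied, so $J\subseteq I$.

Suppose $v\in Q$ carries a pebble during $J$. If it is black, the predecessors of $v$ are pebbled just after its placement. If it is white, they are pebbled just before its removal. Both times lie in $J$. Apply this to the root and work backwards through $Q$.

(b) At most $2s$ of the blocks are occupied at one of the two ends of $I$.

(c) Sort the roots by the first time they are pebbled in $I$, and split them into $r$ consecutive groups of size $M$. Apply (b) to the interval spanned by each group. ∎

Counting arguments of this kind are familiar from time-space trade-offs [LT82]. The next lemma is the usual depth-reduction strategy (compare [AB16]), carried out reversibly.

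**Lemma 4.** Let $G$ have indegree at most two, and let $S$ be a set of non-sink vertices. If every path in $G-S$ has at most $\Delta$ vertices, then $\mathrm{Rev}(G)\le |S|+2\Delta+1$.

*Proof.* Suppose all proper ancestors of $v$ in $S$ are pebbled. To *toggle* $v$, recursively toggle its unpebbled predecessors, place or remove the pebble on $v$, and toggle those predecessors again. All these moves are reversible, and only the state of $v$ changes.

The recursion follows paths of $G-S$ and holds at most two extra pebbles per level. It therefore uses at most $2\Delta$ extra pebbles. Now toggle the vertices of $S$ in topological order, then the sink, and then $S$ in reverse order. ∎

## 3. From a cut problem to pebbling

A *$(k,d)$-instance* is a DAG $X$ in which every path has at most $d$ vertices, together with maps $\mathrm{lo},\mathrm{hi}:V(X)\to[k]$. A path $v_1\to\dots\to v_j$, with $j\ge1$, is *bad* if
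$$\mathrm{lo}(v_1)>\mathrm{hi}(v_j).$$
Let $\tau(X)$ be the least size of a vertex set meeting every bad path. This is a vertex-deletion form of the linear cut problem [EJTT14].

**Theorem 5.** For fixed $k,d$ there are a constant $C$ and a polynomial-time algorithm with the following property. Given a $(k,d)$-instance $X$ with $N\ge2$ vertices, it outputs an integer $T\ge 1$ and a single-sink DAG $G$ of indegree at most two such that
$$T\,\tau(X)\le \mathrm{BW}(G)\le \mathrm{Rev}(G)\le T\,\bigl(\tau(X)+C\log N\bigr).$$

### 3.1 Construction

Set
$$D_c=(N+2)^c,\quad T=D_k,\quad L=2T,\quad s=TN,\quad M=2s+1,\quad r=2dN^d+1 .$$

A *reader* of a vertex set $Z$ is a new balanced binary tree, directed towards its root, with one leaf for each $z\in Z$. That leaf has $z$ as its only predecessor. If $Z$ is empty, the reader is a single source. A reader of $Z$ is a block with input set $Z$.

A *gate over $Z$* consists of $rM$ lower readers of $Z$ and $M$ upper readers of the set of lower roots. Its *outputs* are the $M$ upper roots.

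The graph $G$ has three parts.

1. **Gates.** For $0\le a\le T$ and $0\le\ell\le L$ there is a gate $(a,\ell)$, with output set $P(a,\ell)$, over
$$Z(a,\ell)=P(a,\ell-1)\ \cup\ \{\rho(t,v): 1\le t\le a,\ \ t+D_{\mathrm{hi}(v)}=\ell\}.$$
Here $P(a,-1)=\emptyset$. We call $\ell$ the *level* of the gate.

2. **Copies of $X$.** For $1\le t\le T$ and $v\in V(X)$ there is a reader $Q(t,v)$, with root $\rho(t,v)$, of
$$\{\rho(t,u):u\to v\text{ in }X\}\ \cup\ P\bigl(t-1,\ t+D_{\mathrm{lo}(v)}-1\bigr).$$
The readers with a given $t$ form *copy $t$*.

3. **The sink.** A final reader reads the roots of all the other readers. Its root is the sink.

The graph is acyclic: list the gates with $a=0$, then copy 1, then the gates with $a=1$, and so on. It has indegree at most two and size $N^{O(1)}$. Each reader has depth $O(\log N)$.

### 3.2 Upper bound

Let $B$ be a smallest set meeting all bad paths, and put $S=\{\rho(t,v):t\in[T],\,v\in B\}$. We claim that the levels of the gates met by a path in $G-S$ strictly increase.

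A direct step from one gate to another raises the level by one. Otherwise the path passes between two gates through roots $\rho(t,v_1),\dots,\rho(t,v_j)$, where $v_1\to\dots\to v_j$ avoids $B$. It then goes from level $t+D_{\mathrm{lo}(v_1)}-1$ to level $t+D_{\mathrm{hi}(v_j)}$. The path in $X$ is not bad, so $\mathrm{lo}(v_1)\le\mathrm{hi}(v_j)$ and the level increases.

A path in $G-S$ therefore meets at most $L+1$ gates and at most $(d+2)(L+2)$ readers. It has $O(T\log N)$ vertices. Since $|S|=T\tau(X)$, Lemma 4 gives the upper bound.

### 3.3 Lower bound

Fix a black-white pebbling of $G$. We may assume its space is at most $s=TN$, because $\tau(X)\le N$. Parts (b), (a), (c) and (a) of Lemma 3, applied in that order, give the following.

> **Gate property.** If an interval covers the outputs of a gate over $Z$, it has a subinterval throughout which the gate is occupied and which contains $r$ successive intervals, each covering $Z$. We call these intervals *windows*.

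Consider a pair $(t,p)$, where $t\in[T]$ and $p$ is a bad path of $X$ ending at $v$. Its *level* is $t+D_{\mathrm{hi}(v)}$. The pair is *blocked* at a given time if $Q(t,u)$ is occupied for some vertex $u$ of $p$. There are at most $dN^d$ pairs of any one level, since $p$ and the level determine $t$.

We construct nested intervals $I_0\supseteq I_1\supseteq\cdots$ and gates $(a_i,\ell_i)$ satisfying three conditions.

1. $I_i$ covers $P(a_i,\ell_i)$.
2. Throughout $I_i$, each gate $(a_j,\ell_j)$ with $j<i$ is occupied.
3. Throughout $I_i$, every pair $(t,p)$ with $t\le a_i$ and level greater than $\ell_i$ is blocked.

Start with the whole pebbling and the gate $(T,L)$. Condition 1 holds because the pebbling visits the final reader. Condition 3 is vacuous.

While $\ell_i>0$, apply the gate property to $I_i$ and the gate $(a_i,\ell_i)$. Call a pair $(t,p)$ *current* if $t\le a_i$ and its level is $\ell_i$. There are two cases.

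**Descent.** Suppose that in some window all current pairs are blocked at all times. Take that window as $I_{i+1}$ and move to $(a_i,\ell_i-1)$. All three conditions hold.

**Rewind.** Otherwise every window contains a time at which some current pair is unblocked. By the choice of $r$, one pair $(t,p)$ occurs for three windows. Write $p=v_1\to\dots\to v_j$ and $c=\mathrm{hi}(v_j)$, so that $\ell_i=t+D_c$.

Let $I_{i+1}$ run from an unblocked time in the first of these three windows to an unblocked time in the third. It contains the middle window, so it covers $\rho(t,v_j)\in Z(a_i,\ell_i)$. All of $Q(t,v_1),\dots,Q(t,v_j)$ are unoccupied at both its ends. By repeated use of Lemma 3(a), it visits $Q(t,v_j),\dots,Q(t,v_1)$ and covers the inputs of $Q(t,v_1)$. Move to
$$(a_{i+1},\ell_{i+1})=\bigl(t-1,\ t+D_{\mathrm{lo}(v_1)}-1\bigr).$$
Conditions 1 and 2 hold. Since $p$ is bad, $\mathrm{lo}(v_1)\ge c+1$, and so
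$$\ell_{i+1}-\ell_i\ \ge\ D_{c+1}-D_c-1\ \ge\ ND_c. \tag{1}$$
Thus $a$ has decreased and $\ell$ has increased, so condition 3 also holds.

The pairs $(a_i,\ell_i)$ strictly decrease in lexicographic order. Hence the gates are distinct, and the process stops after some number $m$ of steps with $\ell_m=0$. Descents lower the level by only one, so $m$ is at least the total rise in all rewinds.

Call copy $t$ *settled* if $t\le a_i$ and $\ell_i<t+D_1$ for some $i$. By condition 3, all bad paths in a settled copy are blocked throughout $I_m$. Such a copy therefore holds at least $\tau(X)$ pebbles at every time in $I_m$.

Every copy $t\le a_m$ is settled. So for an unsettled copy $t'$ there is a rewind with $a_{i+1}<t'\le a_i$. In the notation of that rewind,
$$t\le t'\qquad\text{and}\qquad t'+D_1\le \ell_i=t+D_c .$$
At most $D_c$ values of $t'$ satisfy these inequalities. If $u$ copies are unsettled, (1) therefore gives $m\ge Nu$.

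At any time in $I_m$, the $m$ occupied gates and the settled copies together hold at least
$$m+(T-u)\,\tau(X)\ \ge\ Nu+(T-u)\,\tau(X)\ \ge\ T\,\tau(X)$$
pebbles. This proves Theorem 5. ∎

## 4. Hardness of the cut problem

**Theorem 6.** For every integer $K\ge1$ there are $k,d$ such that the following is NP-hard: given a $(k,d)$-instance $X$ and an integer $b\ge 1$, distinguish $\tau(X)\le b$ from $\tau(X)>Kb$.

Lemma 7 and the sensitivity test below are versions of the "rank spreading" lemma and the "pivotality budget" in the hardness proof for directed feedback vertex set [OAI26b], which builds on Svensson [Sve13]. We give the full argument for our problem.

### 4.1 Two lemmas

**Lemma 7.** For all $m\ge3$ and $\gamma>0$ there are $k$ and a rational distribution on $m$-element sets $H\subseteq[k]$ with the following property. For every $g:[k]^2\to[k]$ that is nondecreasing in both arguments, with probability at least $1-\gamma$ the statement "$g(a,b)\ge c$" has the same truth value for all $a<c<b$ in $H$.

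*Proof.* By the minimax theorem, it suffices to choose $k$ so that for every distribution on such functions $g$, some fixed $H$ works with probability at least $1-\gamma$. The payoffs are 0 and 1, so the resulting distribution on $H$ can be taken rational.

Let $E(a,c,b)$ be the event $g(a,b)\ge c$, and put $\varepsilon=\gamma/(3m^3)$. Color each triple $a<c<b$ by $\lfloor\Pr[E(a,c,b)]/\varepsilon\rfloor$. The number of colors does not depend on $k$. For large $k$, Ramsey's theorem gives a monochromatic set $H=\{h_0<\dots<h_{m-1}\}$.

If two triples from $H$ differ in one position, one of their events contains the other. Their symmetric difference then has probability less than $\varepsilon$. Every triple $(a,c,b)$ reaches $(h_0,h_1,h_{m-1})$ in three such changes: first change $a$, then $b$, then $c$. A union bound over the triples finishes the proof. ∎

Let $F$ be a monotone Boolean function on subsets of $[R]$ with $F(\emptyset)=0$ and $F([R])=1$. Given a vector $y$ with distinct entries, add the coordinates to the empty set in decreasing order of their entries. The coordinate that makes $F$ equal to 1 is the *pivot*, $\mathrm{piv}(y)$. It depends only on the relative order of the entries.

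Let $y^{i+}$ and $y^{i-}$ be obtained by making entry $i$ the largest and the smallest, respectively. For a uniformly random order, define
$$p_j=\Pr[\mathrm{piv}(y)=j],\qquad \mathrm{sens}(F)=\sum_i\Pr\bigl[\mathrm{piv}(y^{i+})\ne\mathrm{piv}(y^{i-})\bigr].$$

**Lemma 8.** For every $\Lambda>0$, the sum of those $p_j$ that are smaller than $e^{-2\Lambda}$ is at most $2\,\mathrm{sens}(F)/\Lambda$.

*Proof.* Take the entries of $y$ independent and uniform in $[0,1]$. Let $\mathcal A_j$ be the family of sets $S\subseteq[R]\setminus\{j\}$ with $F(S)=0$ and $F(S\cup\{j\})=1$. Write $\Pr_q$ for a random set containing each available coordinate independently with probability $q$. Define
$$\alpha_j(q)=\Pr_q[S\in\mathcal A_j],$$
$$\beta_j(q)=\sum_{i\ne j}\ \Pr_q\bigl[\text{exactly one of }S\setminus\{i\},\ S\cup\{i\}\text{ lies in }\mathcal A_j\bigr],$$
and $B_j=\int_0^1\beta_j(q)\,dq$.

Conditioning on $y_j=1-q$ gives $p_j=\int_0^1\alpha_j(q)\,dq$. Likewise, the $i$-th term of $\beta_j$ integrates to the probability that exactly one of $\mathrm{piv}(y^{i+})$ and $\mathrm{piv}(y^{i-})$ equals $j$. Hence
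$$\sum_jB_j\le2\,\mathrm{sens}(F).$$

Two standard inequalities hold:
$$|\alpha_j'(q)|\le\beta_j(q),\qquad \alpha_j(q)\ln\frac1{\alpha_j(q)}\le\beta_j(q).$$
The first follows by differentiating one coordinate at a time. The second is subadditivity of entropy [BLM13, Chapter 4], applied to the indicator of $\mathcal A_j$. Indeed, a nonconstant Boolean function of one bit has entropy $q\ln\frac1q$ or $(1-q)\ln\frac1{1-q}$, and both are at most 1.

Suppose $p_j>0$ and $B_j\le\Lambda p_j$. The first inequality gives $\alpha_j(q)\le p_j+B_j\le(1+\Lambda)p_j$ for all $q$. Integrating the second gives
$$\Lambda p_j\ge B_j\ge p_j\ln\frac1{(1+\Lambda)p_j}.$$
So $p_j\ge e^{-\Lambda}/(1+\Lambda)\ge e^{-2\Lambda}$. Every $j$ with $p_j<e^{-2\Lambda}$ therefore has $p_j\le B_j/\Lambda$. Summing proves the lemma. ∎

### 4.2 A system of equations

Put $A=2K+2$ and $\Lambda=16A$. Choose a positive $\eta<\min\{1/(4A),\,e^{-4\Lambda}/2\}$, and let $R$ be given by the Unique Games Theorem. Apply Lemma 7 with
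$$m=2R+3,\qquad\gamma=2^{-R-1}/(4A+R).$$
This fixes $k$ and a distribution on sets $H=\{h_0<\dots<h_{2R+2}\}$. All these objects depend only on $K$.

Given a unique game, a *point* is a pair $(u,y)$, where $u$ is a vertex of the game and $y\in[k]^R$. Write $(u,y)\preceq(u,y')$ if $y\le y'$ coordinatewise. An *assignment* is a map $f$ from points to $[k]$ that is nondecreasing under $\preceq$ and satisfies
$$\min y\le f(u,y)\le\max y .$$

We define weighted equations between points. Draw $H$, and let $y$ be a uniformly random arrangement of $h_2,h_4,\dots,h_{2R}$.

- **Consistency, total weight $4A$.** Draw a constraint $(u,v,\pi)$. Require $f(u,y\circ\pi)=f(v,y)$, where $(y\circ\pi)_j=y_{\pi(j)}$.
- **Sensitivity, total weight $R$.** Draw a random endpoint $u$ of a random constraint, and draw $i\in[R]$. Require $f(u,y^{i+})=f(u,y^{i-})$, where entry $i$ is replaced by $h_{2R+2}$ and by $h_0$, respectively.

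Each outcome gives one equation, whose weight is its probability times the stated total.

**Completeness.** Suppose $\lambda$ satisfies at least a $1-\eta$ fraction of the constraints. Set $f(u,y)=y_{\lambda(u)}$. A sensitivity equation fails only when $i=\lambda(u)$. The violated weight is therefore at most $4A\eta+1\le2$.

**Soundness.** Suppose an assignment $f$ violates weight at most $A-1$. We construct a labeling satisfying more than an $\eta$ fraction of the constraints.

For $S\subseteq[R]$, let $g_{u,S}(a,b)$ be the value of $f(u,\cdot)$ on the vector equal to $b$ on $S$ and to $a$ elsewhere. Call $H$ *good for $u$* if the conclusion of Lemma 7 holds for all $2^R$ functions $g_{u,S}$. This fails with probability at most $2^R\gamma$.

If $H$ is good for $u$, let $F_u(S)$ be the common truth value for $g_{u,S}$. Then $F_u$ is monotone, $F_u(\emptyset)=0$ and $F_u([R])=1$. If $H$ is not good for $u$, choose any $F_u$ with these three properties. Write $\mathrm{piv}_u$ for the pivot under $F_u$, and call the entry at the pivot the *pivot value*.

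Suppose $H$ is good for $u$ and $y$ has distinct entries among $h_0,h_2,\dots,h_{2R+2}$. For $c=h_{2p+1}$ and $S=\{i:y_i>c\}$, monotonicity gives
$$g_{u,S}(h_0,h_{2p+2})\le f(u,y)\le g_{u,S}(h_{2p},h_{2R+2}).$$
Hence $f(u,y)\ge c$ exactly when $F_u(S)=1$, that is, exactly when the pivot value exceeds $c$. It follows that if an equation holds and $H$ is good for the vertices involved, then its two sides have equal pivot values.

The weight of the equations with unequal pivot values is thus at most
$$A-1+(4A+R)\cdot2\cdot2^R\gamma=A .$$
Fix an $H$ for which this weight, conditioned on $H$, is at most $A$. The consistency equations give
$$\Pr\bigl[\pi(\mathrm{piv}_u(y\circ\pi))\ne\mathrm{piv}_v(y)\bigr]\le\tfrac14. \tag{2}$$
In a sensitivity equation, different pivots have different pivot values. So, over a random constraint,
$$\mathbb E\bigl[\mathrm{sens}(F_u)+\mathrm{sens}(F_v)\bigr]\le2A. \tag{3}$$

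Let $L_u$ be the set of coordinates that are the pivot of $F_u$ with probability at least $e^{-2\Lambda}$. Then $|L_u|\le e^{2\Lambda}$. By Lemma 8 and (3), the probability that one of the two pivots in (2) lies outside its list is at most $4A/\Lambda=1/4$.

Thus $\pi(L_u)\cap L_v\ne\emptyset$ for at least half of the constraints. Label each vertex by a random element of its list, or arbitrarily if the list is empty. The expected fraction of satisfied constraints is at least $e^{-4\Lambda}/2>\eta$, as required.

Finally, clear denominators. We obtain a polynomially bounded integer $U$ and a multiset $\mathcal E$ of $(4A+R)U$ unweighted equations. Let $\nu$ be the least number of them violated by an assignment. We have shown that it is NP-hard to distinguish
$$\nu\le2U\qquad\text{from}\qquad\nu>(2K+1)U. \tag{4}$$

### 4.3 From equations to bad paths

Put $d=2k(4A+R)$, so that $2k|\mathcal E|=dU$. The *ends* of an equation $e$ are the two points it compares.

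The DAG $X$ has vertex set $\mathcal E\times[d]$. It has an edge $(e,i)\to(e',i')$ whenever $i<i'$ and some end of $e$ is $\preceq$ some end of $e'$. If the ends of $e$ have vectors $y$ and $y'$, set
$$\mathrm{lo}(e,i)=\max(\min y,\min y'),\qquad \mathrm{hi}(e,i)=\min(\max y,\max y').$$
We claim that
$$d(\nu-U)\le\tau(X)\le d\nu. \tag{5}$$
Together, (4) and (5) prove Theorem 6 with $b=2dU$.

For the upper bound, take an optimal assignment and delete all $d$ copies of each violated equation. Give every remaining vertex the common value of its two ends. This value lies between $\mathrm{lo}$ and $\mathrm{hi}$ and is nondecreasing along edges. So no bad path remains.

For the lower bound, let $B$ meet every bad path. For $w\notin B$, let $\psi(w)$ be the maximum of $\mathrm{lo}(v_1)$ over all paths $v_1\to\dots\to w$ in $X-B$. Then $\mathrm{lo}(w)\le\psi(w)\le\mathrm{hi}(w)$, and $\psi$ is nondecreasing along the edges of $X-B$.

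For $0\le i\le d$ and a point $x=(u,y)$, define $f_i(x)$ as the maximum of $\min y$ and all values $\psi(e,i')$ such that
$$i'\le i,\qquad (e,i')\notin B,\qquad\text{and some end of }e\text{ is }\preceq x .$$
Each of these values is at most $\mathrm{hi}(e,i')\le\max y$. So every $f_i$ is an assignment, and $f_{i-1}\le f_i$.

Suppose $(e,i)\notin B$ and $e$ has ends $x,x'$. Every vertex contributing to $f_{i-1}(x)$ or $f_{i-1}(x')$ has an edge to $(e,i)$, and $\mathrm{lo}(e,i)$ is at least the minimum entry of each end. Therefore
$$\max\bigl(f_{i-1}(x),f_{i-1}(x')\bigr)\le\psi(e,i)\le\min\bigl(f_i(x),f_i(x')\bigr).$$
If $f_{i-1}$ violates $e$, it follows that $f_i(x)+f_i(x')>f_{i-1}(x)+f_{i-1}(x')$. For a fixed $e$, this can happen for at most $2k$ values of $i$.

Counting the violations of $f_0,\dots,f_{d-1}$ gives $d\nu\le|B|+2k|\mathcal E|=|B|+dU$. This proves (5) and Theorem 6. ∎

### 4.4 Proof of Theorem 1

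Suppose it is NP-hard to distinguish $\tau(X)\le b$ from $\tau(X)>K'b$ on $(k,d)$-instances. Fix $\varepsilon>0$. Replace $X$ by polynomially many disjoint copies of itself and scale $b$ accordingly, so that $C\log N\le\varepsilon b$. By Theorem 5, it is then NP-hard to distinguish
$$\mathrm{Rev}(G)\le(1+\varepsilon)Tb\qquad\text{from}\qquad\mathrm{BW}(G)>K'Tb .$$
Part (a) now follows from Theorem 6.

For part (b), properly color a graph of maximum degree 3 with four colors. Direct each edge from its higher color to its lower color, and let $\mathrm{lo}$ and $\mathrm{hi}$ both be the color. This is a $(4,4)$-instance whose bad paths are exactly the paths containing an edge. Hence $\tau$ is the vertex cover number. Take $K'=1+\delta$ and $\varepsilon<\delta$. ∎

## 5. Black-white pebbling at indegree two

We now prove Theorem 2. Each vertex is replaced by a gadget that holds almost half of the pebble budget for a long time. During that time no other gadget can be computed from start to finish. This forces all the predecessors to be present at once.

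### 5.1 Construction and upper bound

Put $s=2n+2$, $M=2s+1$ and $r=2n+1$.

A *comb* over $\{z_1,\dots,z_p\}$ consists of two new sources and new vertices $c_0,\dots,c_p$. The predecessors of $c_0$ are the two sources. The predecessors of $c_j$, for $j\ge1$, are $c_{j-1}$ and $z_j$. A comb is a block with root $c_p$.

Replace each vertex $v$ of $G_0$ by a gadget $\Gamma_v$ with layers $0,\dots,n$.

- Layer 0 has $rM$ combs over the roots of the gadgets of the predecessors of $v$.
- Each layer $j$ with $1\le j<n$ has $M$ combs over the roots of layer $j-1$.
- Layer $n$ has one comb over the roots of layer $n-1$. Its root is the root of $\Gamma_v$.

The resulting graph $G$ has polynomial size, indegree two and a single sink.

Suppose the roots of the predecessor gadgets are pebbled. A black pebble can be left on the root of a layer-0 comb using three pebbles of $\Gamma_v$. For a layer-$j$ comb, $j+3$ pebbles suffice: keep one pebble on the comb while recursively pebbling its next input. So a black pebble can be left on the root of $\Gamma_v$ using $n+3$ pebbles of $\Gamma_v$.

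Reversing time and exchanging colors shows that a white pebble can be removed from the root at the same cost. Simulating an optimal pebbling of $G_0$ on the roots gives
$$\mathrm{BW}(G)\le(\mathrm{BW}(G_0)-1)+(n+3)\le s .$$

### 5.2 Lower bound

Fix an optimal pebbling of $G$, of space $\sigma\le s$, and extend it as in Section 2. An *episode* of $v$ is a maximal interval throughout which $\Gamma_v$ is occupied and in which its root is pebbled at some time.

Let $E$ be an episode of $v$. Extended by one time step at each end, it visits the top comb of $\Gamma_v$. Apply Lemma 3(a) and (b) alternately down the layers, and then apply (c). We obtain an interval $J\subseteq E$ with two properties:

- throughout $J$, layers $1,\dots,n$ of $\Gamma_v$ hold at least $n$ pebbles;
- $J$ contains $r$ successive windows, each visiting a layer-0 comb.

Each window covers the roots of all predecessor gadgets. It also contains a time when a layer-0 vertex $c_0$ and its two sources are pebbled together. At that time $\Gamma_v$ holds at least $n+3$ pebbles. In particular, every episode contains a time with at least $n+3$ pebbles in its gadget.

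Let $u$ be a predecessor of $v$. No episode of $u$ is contained in $J$, since that would require $2n+3>s$ pebbles. So every episode of $u$ that meets $J$ contains an end of $J$.

The times of $J$ lying in no episode of $u$ are therefore consecutive. Call this set the *gap* of $u$. The gap contains no whole window, because every window covers the root of $\Gamma_u$. Hence it meets at most two windows.

Since $r>2n$, some window avoids the gaps of all predecessors. Choose in that window a time $\theta(E)$ at which $\Gamma_v$ holds at least $n+3$ pebbles. At this *critical time*:

- every predecessor of $v$ has an episode in progress;
- at most $\sigma-(n+3)+1=\sigma-n-2$ episodes, including $E$, are in progress.

Distinct episodes have distinct critical times, because $2(n+3)>s$. List these times as $\theta_1<\theta_2<\cdots$. Let $C_i$ be the set of episodes containing $\theta_i$, and put $C_0=\emptyset$. Each episode belongs to a consecutive range of the sets $C_i$, and this range includes the index of its own critical time.

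We pebble $G_0$, using one pebble on $v$ for each episode of $v$. For $i=1,2,\dots$, do the following.

1. Remove the pebbles of the episodes in $C_{i-1}\setminus C_i$. Their critical times have passed, so by step 3 these pebbles are black.
2. Place white pebbles for the episodes in $C_i\setminus C_{i-1}$.
3. Take the episode whose critical time is $\theta_i$. All predecessors of its vertex are pebbled. Remove its white pebble and place a black one.

All moves are legal, and at most $\sigma-n-2$ pebbles are ever present. At the end all pebbles are black. The last episode of the sink continues to the end of the original pebbling, so the sink still has its pebble. Remove the others. This proves $\mathrm{BW}(G_0)\le\sigma-n-2$, and hence the stated equality.

PSPACE-hardness follows from [HP10]. Membership in PSPACE follows by guessing the moves and applying Savitch's theorem. ∎

**Remark on sliding.** Some definitions also allow a black pebble to slide from a predecessor to its successor, and a white pebble to slide the other way, when the other predecessors are pebbled. For a graph with an edge this lowers the price by exactly one, so the convention does not affect the hardness result.

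Indeed, a slide can be simulated with one extra pebble. Conversely, every configuration of maximum size in an ordinary pebbling is entered by a placement on some $x$ and left by a removal from some $y$. If $x=y$, delete both moves. Otherwise the moves can be swapped, except in two cases.

- The new pebble is black and $y$ is a predecessor of $x$. Make $y$ black if necessary, and slide its pebble to $x$.
- The removed pebble is white and $x$ is a predecessor of $y$. Slide it to $x$, and then make it black if necessary.

Each change avoids the maximum configuration.

## 6. What remains open

We have not proved hardness for a factor that grows with the size of the graph, or PSPACE-hardness of multiplicative approximation. The third question in [CLNV], on the largest possible gap between $\mathrm{Rev}$ and $\mathrm{Peb}$, also remains open.

## References

- [AB16] J. Alwen, J. Blocki. Efficiently computing data-independent memory-hard functions. CRYPTO 2016.
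- [AK00] P. Alimonti, V. Kann. Some APX-completeness results for cubic graphs. *Theoret. Comput. Sci.* 237, 2000.
- [ALMSS98] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM* 45, 1998.
- [Ben89] C. Bennett. Time/space trade-offs for reversible computation. *SIAM J. Comput.* 18, 1989.
- [BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford, 2013.
- [BLZ20] J. Blocki, S. Lee, S. Zhou. Approximating cumulative pebbling cost is Unique Games hard. ITCS 2020; arXiv:1904.08078.
- [Bon26] É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558.
- [Cha13] S. M. Chan. Just a pebble game. CCC 2013.
- [CLNV] S. M. Chan, M. Lauria, J. Nordström, M. Vinyals. Hardness of approximation in PSPACE and separation results for pebble games. FOCS 2015; arXiv:2305.19104.
- [CS76] S. Cook, R. Sethi. Storage requirements for deterministic polynomial time recognizable languages. *JCSS* 13, 1976.
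- [DL17] E. Demaine, Q. Liu. Inapproximability of the standard pebble game and hard to pebble graphs. WADS 2017; arXiv:1707.06343.
- [EJTT14] R. Erbacher, T. Jaeger, N. Talele, J. Teutsch. Directed multicut with linearly ordered terminals. arXiv:1407.7498.
- [GLT80] J. Gilbert, T. Lengauer, R. Tarjan. The pebbling problem is complete in polynomial space. *SIAM J. Comput.* 9, 1980.
- [HP10] P. Hertel, T. Pitassi. The PSPACE-completeness of black-white pebbling. *SIAM J. Comput.* 39, 2010.
- [Kho02] S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
- [LT82] T. Lengauer, R. Tarjan. Asymptotically tight bounds on time-space trade-offs in a pebble game. *J. ACM* 29, 1982.
- [OAI26a] OpenAI. The Unique Games Theorem, Theorem 1.1. Preprint, September 2026, github.com/openai/math.
- [OAI26b] OpenAI. Constant-factor hardness of directed feedback vertex set. Preprint, September 2026, github.com/openai/math.
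- [PH70] M. Paterson, C. Hewitt. Comparative schematology. Project MAC Conference, 1970.
- [Sve13] O. Svensson. Hardness of vertex deletion and project scheduling. *Theory Comput.* 9, 2013.
- [WAPL14] Y. Wu, P. Austrin, T. Pitassi, D. Liu. Inapproximability of treewidth and related problems. *JAIR* 49, 2014.
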